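\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\Sph}{\widehat{\mathbb C}}
\newcommand{\G}{\mathbf G}
\newcommand{\Tr}{\mathcal T}
\newcommand{\Se}{\mathsf S}
\newcommand{\hl}{\mathbf{hl}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}

\begin{document}

\title[Sharp virtual domination]{Correction along quasi-Fuchsian surfaces and sharp virtual domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed hyperbolic 3-manifold $M$ virtually dominates every closed oriented 3-manifold $N$ as efficiently as the simplicial volume allows: there are finite covers $M'$ of $M$ and maps $f:M'\to N$ for which $\|M'\|/\deg f$ is arbitrarily close to $\|N\|$. One step of the proof resembles the correction method behind the Ehrenpreis conjecture, with closed geodesics in a surface replaced by closed quasi-Fuchsian surfaces in a 3-manifold.
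\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $N$ be two closed hyperbolic 3-manifolds (closed manifolds are oriented, and they are connected unless we say otherwise). If $M'$ is a finite cover of $M$ and $f:M'\to N$ is any map, then
\begin{equation}\label{eq-GT}
\deg(f)\Vol(N)\le \Vol(M').
\end{equation}
By a theorem of Gromov and Thurston \cite[Theorem 6.4]{thurston}, equality forces $f$ to be homotopic to a covering, so it can occur only when $M$ and $N$ are commensurable. The Ehrenpreis conjecture, proved by Kahn and Markovic \cite{KM2}, says that any two closed hyperbolic surfaces are nearly commensurable. In dimension three, Mostow rigidity forbids homeomorphisms between finite covers of incommensurable manifolds. One can still ask whether \eqref{eq-GT} can be brought arbitrarily close to equality. We prove that it can.

\begin{theorem}\label{thm-main}
Let $M$ and $N$ be closed hyperbolic 3-manifolds and let $K>1$. There are a finite cover $M'$ of $M$ and a map $f:M'\to N$ such that
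\[
\Vol(M')\le K\deg(f)\Vol(N).
\]
\end{theorem}

Write $\|N\|$ for the simplicial volume. It satisfies $\|M'\|\ge\deg(f)\|N\|$, and on hyperbolic manifolds it equals $\Vol/v_3$, where $v_3$ is the volume of the regular ideal tetrahedron. The theorem extends to all targets.

\begin{corollary}\label{cor-all}
Let $M$ be a closed hyperbolic 3-manifold, let $N$ be any closed 3-manifold, and let $\epsilon>0$. There are a finite cover $M'$ of $M$ and a map $f:M'\to N$ of positive degree such that
\[
\|M'\|\le \deg(f)\,(\|N\|+\epsilon).
\]
\end{corollary}

\begin{proof}
By Proposition \ref{prop-target} in the Appendix, there are a closed hyperbolic manifold $N_1$ and a map $N_1\to N$ of some degree $D>0$ with $\|N_1\|\le D(\|N\|+\epsilon/2)$. Apply Theorem \ref{thm-main} to $M$ and $N_1$ with $K$ close to $1$, and compose the two maps.
\end{proof}

Milnor and Thurston \cite{MT} call an invariant of manifolds a characteristic number if it is multiplicative under finite covers. On hyperbolic 3-manifolds, volume turns out to be the only one that bounds mapping degrees.

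\begin{corollary}\label{cor-char}
Let $I$ be a characteristic number of closed 3-manifolds with values in $[0,\infty)$. Suppose that $I(M)\ge\deg(f)I(N)$ for every map $f:M\to N$. Then there is a constant $c$ such that $I(N)\le c\|N\|$ for all $N$, with equality whenever $N$ is hyperbolic.
\end{corollary}

\begin{proof}
Let $M$ be hyperbolic and set $c_M=I(M)/\|M\|$. Corollary \ref{cor-all} gives $I(N)\le I(M')/\deg f\le c_M(\|N\|+\epsilon)$ for every $\epsilon>0$. If $N$ is hyperbolic this yields $c_N\le c_M$, and the two are equal by symmetry.
\end{proof}

Gaifullin \cite{gaifullin} found hyperbolic 3-manifolds that virtually dominate all closed 3-manifolds. Sun \cite{sun} proved that every closed hyperbolic 3-manifold does so, using the three-dimensional good pants homology of Liu and Markovic \cite{LM}; see \cite{LS,sun3} for maps of degree one and for other domains. The strongest earlier estimate that we know of is due to Derbez, Liu, Sun and Wang \cite{DLSW}. They prove Corollary \ref{cor-all} with an additional factor $c(M)$ on the right, and their argument leaves the best factor undetermined. We show that it is $1$. A different three-dimensional form of the Ehrenpreis conjecture, which does not ask for a globally defined map, is discussed by Francaviglia, Frigerio and Martelli \cite{FFM}.

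Our correction step resembles that of \cite{KM2}. We use Bowen's method \cite{bowen} for moving free groups into lattices, the nearly geodesic surfaces of \cite{KM1,LM}, and the virtual retractions of Agol and Haglund--Wise \cite{agol,HW}. The idea of building a domination by attaching thickened nearly geodesic surfaces to a handlebody is Sun's \cite{sun}. We obtain no bound on the degree of the cover, and we treat only closed hyperbolic domains.

\subsection*{Outline}
In \cite{KM2}, equidistribution produces a collection of pants that almost closes up. The error is a formal sum of good curves. It is cancelled by adding pants, whose weight is controlled by the size of the error and is negligible in comparison with the original collection. Our argument has a similar shape one dimension higher. Pants are replaced by compact 3-manifolds that are immersed in $M$ and mapped to $N$, and curves are replaced by closed quasi-Fuchsian surfaces with maps to $N$. Virtual retractions show that the errors we meet are boundaries. If the surfaces come from a fixed finite list, it follows that an error can be cancelled at a cost linear in its size. This is the Correction Theorem of Section 2.

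The approximate solution comes from a Schottky manifold with a very large core and a fixed conformal boundary. By Bowen's method, a finite cover of this handlebody can be placed almost isometrically in both $M$ and $N$ (Section 3). Its boundary is small compared to its volume, but it is a single surface of enormous genus, so the Correction Theorem does not apply to it.

Most of the work goes into breaking up this boundary. We first join the handlebody to its mirror image by many handles. The new boundary is cut into pairs of pants by curves of bounded length (Section 4). Many of these curves represent the same closed geodesics in $M$ and in $N$. For two such curves we construct a connector, which has the effect of cutting the boundary along both and regluing it crosswise (Section 5). Every permutation is a product of two involutions, so two layers of connectors can reglue the pants in any admissible pattern. In Section 6 we choose a pattern in which all components have bounded size.

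\subsection*{A word on notation}
We let $\G=\mathrm{PSL}(2,\C)$. Until the Appendix, $M=\Hy/\Gamma$ and $N=\Hy/\Lambda$ are fixed, and all constants may depend on them. We write
\[
a_t(z)=e^tz\quad(t\in\C),\qquad j_r(z)=r^2/z,\qquad \Se_\theta=\{z\in\C^*:|\arg z|\le\theta\}.
\]
If $\gamma=\xi a_\ell\xi^{-1}$ with $\re\ell>0$ and $|\im\ell|<\pi$, we define the $\gamma$-invariant \emph{spiral}
\[
\Se(\xi,\theta)=\xi\big(\{e^{t\ell+i\varphi}:t\in\R,\ |\varphi|\le\theta\}\big).
\]
A bar denotes complex conjugation, on $\Sph$, on $\Hy$ and on $\G$. Triangulations of 3-manifolds need not be simplicial.

\section{Constructing efficient covers}

\subsection{Placements}
Let $X$ be a compact oriented triangulated 3-manifold, with a homomorphism $\rho$ from the fundamental group of each component to $\G$. A \emph{placement} is a $\rho$-equivariant map from the vertices of the universal cover to $\Hy$. Its \emph{volume} is the sum, over the tetrahedra of $X$, of the signed volumes of the corresponding geodesic tetrahedra. Each term is at most $v_3$ in absolute value, and a placement on a subcomplex always extends to $X$. If $X$ is closed and $\rho$ is induced by a map $f:X\to N$, then every placement has volume $\deg(f)\Vol(N)$; see \cite[\S6.1]{thurston}.

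\subsection{Pieces and their boundaries}
A \emph{Kleinian manifold over $M$} is a finite disjoint union of manifolds $(\Hy\cup\Omega(G))/G$, where $G<\Gamma$ is convex cocompact of infinite index and $\Omega(G)$ is its domain of discontinuity. We are free to conjugate $G$ in $\Gamma$. Such a component is homeomorphic to the closed $1$-neighbourhood $C(G)$ of the convex core of $\Hy/G$. The manifold $C(G)$ has $C^1$ boundary and is naturally immersed in $M$.

\begin{definition}
An \emph{interface} is a closed oriented triangulated surface $\Sigma$ with maps $\iota:\Sigma\to M$ and $f:\Sigma\to N$. We require $\iota$ to be an orientation preserving homeomorphism onto a component of $\partial C(S)$, for some quasi-Fuchsian group $S<\Gamma$, followed by the immersion in $M$. By $-\Sigma$ we mean the same data with the opposite orientation.
\end{definition}

\begin{definition}
A \emph{piece} is a compact oriented triangulated 3-manifold $X$, possibly disconnected, with an orientation preserving local embedding $\iota:X\to M$ and a map $f:X\to N$. Each boundary component, with its triangulation and its two maps, is identified with $\Sigma$ or $-\Sigma$ for some interface $\Sigma$. The piece is \emph{convex} if each component, with its map to $M$, is of the form $C(G)$.
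\end{definition}

We write $|X|$ for the number of tetrahedra, and we regard $\partial X$ as an element of the free abelian group on the interfaces. If $\partial X=0$, we can glue the copies of each $\Sigma$ to the copies of $-\Sigma$. The two sides of a glued surface are mapped locally to opposite sides of its image in $M$. So the result is a finite, possibly disconnected, cover of $M$ with a map to $N$.

\subsection{The Correction Theorem}

\begin{theorem}[Correction Theorem]\label{thm-correction}
Let $\mathcal S$ be a finite set of interfaces. There is a constant $C(\mathcal S)$ with the following property. If $X$ is a convex piece with $b$ boundary components, all from $\mathcal S$, then there are an integer $k\ge1$ and a piece $X'$ such that
\[
\partial X'=-k\,\partial X\qquad\text{and}\qquad |X'|\le C(\mathcal S)\,kb .
\]
\end{theorem}

\begin{proof}
We first show that every convex piece $X$ has a complement, that is, a piece $X^c$ with $\partial X^c=-\partial X$. We may assume that $X=C(G)$. The group $\Gamma$ is virtually compact special \cite{agol}, so its quasiconvex subgroup $G$ is separable and is a retract of a finite index subgroup \cite{HW}. By Scott's criterion \cite{scott}, we can shrink this subgroup to a finite index subgroup $\Gamma_1\supset G$ such that $X$ embeds in $M_1=\Hy/\Gamma_1$. The retraction $\Gamma_1\to G$ followed by $f_*:G\to\Lambda$ extends $f_*$. Since $N$ is aspherical, $f$ extends to $M_1$. Let $X^c$ be the closure of $M_1\setminus X$, with a triangulation that extends the one on its boundary.

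Now consider the subspace of $\Q\mathcal S$ spanned by the boundaries of all convex pieces whose boundary components are from $\mathcal S$. Choose such pieces $X_1,\dots,X_m$ whose boundaries form a basis, and fix their complements. For $X$ as in the statement, we can write
\[
k\,\partial X=\sum c_i\,\partial X_i,\qquad c_i\in\Z,\qquad \sum|c_i|\le C_1kb,
\]
where $k\ge1$ and $C_1$ depends only on the basis. Let $X'$ consist of $c_i$ copies of $X_i^c$ for each $c_i>0$, and $|c_i|$ copies of $X_i$ for each $c_i<0$.
\end{proof}

\begin{remark}
The map $M_1\to N$ in this proof has degree zero, because it factors through $G$ on fundamental groups. So the complement of $X$ itself would cancel everything that $X$ contributes to the degree. This is why we use complements only for the fixed basis.
\end{remark}

\subsection{A proof of Theorem \ref{thm-main}}
Sections 3--6 are devoted to the next statement. In it, $\mathcal S$ and $C$ are chosen before $\omega$.

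\begin{theorem}\label{thm-bulk}
There are a finite set $\mathcal S$ of interfaces and a constant $C$ such that the following holds for arbitrarily large $\omega$. There are an integer $n\ge1$, a convex piece $W$ with boundary components from $\mathcal S$, and a triangulated 3-dimensional submanifold $U\subset W$, such that
\begin{enumerate}
\item $W$ has at most $Cn$ boundary components and at most $Cn$ tetrahedra outside $U$;
\item for each of the homomorphisms $\iota_*$ and $f_*$, the manifold $U$ has a placement whose volume is within $4n$ of $4n\omega$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Apply the Correction Theorem to $W$, and glue $k$ copies of $W$ and the correcting piece. We obtain a finite cover $M'$ of $M$ and a map $f:M'\to N$. At most $C_2kn$ tetrahedra lie outside the copies of $U$, where $C_2$ does not depend on $\omega$. Extending the placements in (2) to $M'$, we find
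\begin{align*}
\Vol(M')&\le kn\,(4\omega+4+C_2v_3),\\
\deg(f)\Vol(N)&\ge kn\,(4\omega-4-C_2v_3).
\end{align*}
For large $\omega$ this gives $\Vol(M')\le K\deg(f)\Vol(N)$. Both sides are additive over the components of $M'$, so some component satisfies the same inequality.
\end{proof}

\section{Large handlebodies and equidistribution}

\subsection{The Large Handlebody Lemma}
Fix a closed hyperbolic surface $Y$ of genus two. By Koebe's retrosection theorem, every handlebody $H$ with oriented boundary $Y$ is the Kleinian manifold of a Schottky group with conformal boundary $Y$. This gives $Y$ a complex projective structure that depends on $H$.

\begin{lemma}[Large Handlebody Lemma]\label{lemma-large}
There is a sequence of such handlebodies $H_d$ whose projective structures converge to a projective structure $P$ on $Y$, with the following property. Fix a smooth triangulation of $Y$ and extend it over each $H_d$. Then $H_d$ has a placement of volume $\omega_d$, where $\omega_d\to\infty$.
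\end{lemma}

\begin{proof}
The developing map of the structure given by $H$ is injective on each hyperbolic disc whose radius is the injectivity radius of $Y$. By the Kraus--Nehari inequality, its Schwarzian derivative is bounded in terms of $Y$ alone. Hence these projective structures form a precompact family.

Consider the Epstein surfaces of the hyperbolic metric on $Y$ scaled by $e^t$; see \cite[\S3]{BBB}. They are equidistant surfaces in the Schottky manifold, and their fundamental forms are explicit functions of $t$ and the Schwarzian. There is therefore a $t_0$, independent of $H$, such that they are immersed and strictly convex for $t\ge t_0$. They are embedded for large $t$, and remain so down to $t_0$. Indeed, at a first self-contact the convex region they bound in $\Hy$ would have two opposite supporting half-spaces, and would lie in a plane. Let $E(H)\cong H$ be the compact region bounded by the level $t_0$. The metrics on the collar $Y\times[t_0,t_0+1]$ form a precompact family in the $C^\infty$ topology.

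Every closed 3-manifold $Z$ with a Heegaard splitting of genus two is obtained by gluing two of our handlebodies $H$ and $H'$ by the identity of $Y$. Join $E(H)$ to $E(H')$ by a copy of $Y\times[0,1]$, on which we interpolate between the two collar metrics with a fixed cutoff function. This gives $Z$ a metric with uniformly bounded curvature. By Gromov's inequality \cite[\S0.5]{gromov},
\[
\|Z\|\le C\big(\Vol E(H)+\Vol E(H')+1\big).
\]
The left side is unbounded: two-bridge knots have tunnel number one and unbounded volume \cite{lackenby}, and we can take their long Dehn fillings. So we can choose $H_d$ with $\Vol E(H_d)\to\infty$, and pass to a subsequence along which the projective structures converge.

Place the vertices by the homeomorphism $H_d\to E(H_d)$. By Stokes' theorem, $\omega_d$ differs from $\Vol E(H_d)$ by the signed volume swept out in straightening the boundary triangles. This is bounded, again by precompactness.
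\end{proof}

\subsection{A circular triangulation}\label{sec-circular}
Choose a fine simplicial triangulation $\Tr$ of $(Y,P)$ whose edges are circular arcs and whose angles are all positive. To obtain one, take a fine geodesic triangulation with angles bounded below, and replace each edge by its chord in a chart from a fixed finite atlas. For each vertex $p$, fix an open disc $D_p$ containing the closed star of $p$, and an injective projective chart $z_p$ with values in $\C$, defined near the closure of $D_p$, with $z_p(p)=0$.

Orient the edges. If $e$ goes from $p$ to $q$, choose $m_e\in\G$ that takes the ray $[0,\infty]$ onto $z_p(e)$ and fixes $0$. We fix a small $\theta>0$ such that the \emph{lenses} $z_p^{-1}m_e(\Se_\theta)$ have closures in $D_p\cap D_q$, are pairwise disjoint, and make positive angles with one another at common tips. From now on $\Tr$ and $\theta$ are fixed, and $\omega_d$ refers to $\Tr$.

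\subsection{Moving the handlebody into the two lattices}
The following lemma is due to Bowen \cite{bowen}. We include its short proof.

\begin{lemma}\label{lemma-bowen}
Let $\Delta$ be a cocompact lattice in a Lie group $L$, let $F<L$ be free on $a,b$, and let $O$ be a neighbourhood of the identity. There are a finite index subgroup $F'<F$, a homomorphism $\rho:F'\to\Delta$ and a map $\phi:F\to L$ such that
\[
\phi(h'h)=\rho(h')\phi(h),\qquad \phi(hs)\in\phi(h)\,s\,O
\]
for all $h'\in F'$, $h\in F$ and $s\in\{a,b\}$.
\end{lemma}

\begin{proof}
Partition $\Delta\backslash L$ into finitely many small sets $X_i$ of positive Haar measure $w_i$, and choose $x_i\in X_i$. Let $w^s_{ij}$ be the measure of $X_is\cap X_j$. If the sets are small enough and $w^s_{ij}>0$, then $x_j=x_isu^s_{ij}$ for some $u^s_{ij}\in O$. Invariance of the measure gives
\[
\sum_jw^s_{ij}=w_i=\sum_jw^s_{ji}.
\]
These equations have a solution in non-negative integers with the same support. Such a solution gives a finite right $F$-set whose points $o$ carry indices $i(o)$, with $w^s_{i(o)i(os)}>0$ for all $o$ and $s$. Let $F'$ be the stabilizer of a point $o$. Let $\phi(1)$ be a lift of $x_{i(o)}$, and define $\phi$ on the Cayley tree by $\phi(hs)=\phi(h)\,s\,u^s_{i(oh)i(ohs)}$. For $h'\in F'$, the map $h\mapsto\phi(h'h)$ obeys the same recursion, and $\rho(h')=\phi(h')\phi(1)^{-1}$ lies in $\Delta$.
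\end{proof}

Let $F_d$ be the Schottky group of $H_d$, and let $\widetilde\Tr$ be the lift of $\Tr$ to $\Omega(F_d)$. We keep the notation $D_p$, $z_p$, $m_e$ for lifted vertices and edges.

\begin{proposition}\label{prop-transfer}
Let $\eta>0$ be small, and let $d$ be large given $\eta$. There are a cover $U^+\to H_d$ of some finite degree $n$ and homomorphisms $\rho^\pm=(\rho_M^\pm,\rho_N^\pm):\pi_1(U^+)\to\Gamma\times\Lambda$ with the following properties. Here $U^-$ is $U^+$ with the opposite orientation.
\begin{enumerate}
\item $U^\pm$ is a Kleinian manifold over $M$ with holonomy $\rho_M^\pm$. We denote the developing map of its boundary by $\psi^\pm:\Omega(F_d)\to\Sph$.
\item For each of $\rho_M^\pm$ and $\rho_N^\pm$, the manifold $U^\pm$ has a placement whose volume is within $n$ of $n\omega_d$.
\item To the vertices $p$ of $\widetilde\Tr$ one can assign, $\rho^\pm$-equivariantly, elements $\mathbf g_p^\pm\in\G\times\G$ whose first coordinates $g_p^\pm$ satisfy
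\[
|(g_p^+)^{-1}\psi^+-z_p|<\eta,\qquad |(g_p^-)^{-1}\psi^--\bar z_p|<\eta\qquad\text{on }D_p.
\]
For adjacent $p$ and $q$, the elements $(\mathbf g_p^\pm)^{-1}\mathbf g_q^\pm$ lie in a compact set independent of $d$ and $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $F_d$ in $\G^4$ by $h\mapsto(h,h,\bar h,\bar h)$. Apply Lemma \ref{lemma-bowen} to the lattice $(\Gamma\times\Lambda)^2$, with $O$ very small given $d$ and $\eta$. Write the results as $(\rho^+,\rho^-)$ and $(\phi^+,\phi^-)$, and let $U^+$ be the cover corresponding to $F'$. We discuss the sign $+$; the other is its complex conjugate.

Let $\phi$ be the first coordinate of $\phi^+$, so that $\phi(hs)=\phi(h)su_{h,s}$. Choose a closed fundamental domain $D$ for $F_d$, bounded by disjoint smooth curves $c_s$ and $sc_s$, where $s=a,b$. Let $D(h)$ be the nearby domain bounded by the curves $c_s$ and $su_{h,s}c_s$. Choose homeomorphisms $\psi_h:D\to D(h)$, uniformly close to the identity and depending only on $F'h$, that equal the identity on $c_s$ and $su_{h,s}s^{-1}$ on $sc_s$. The maps $\phi(h)\psi_hh^{-1}$ on the domains $hD$ fit together to form an equivariant map $\psi^+$.

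Adjacent domains $\phi(h)D(h)$ lie on opposite sides of their common curve. So these domains are nested in the same way as the domains $hD$, and $\psi^+$ is injective. Their union over a Schreier transversal of $F'$ is bounded by disjoint Jordan curves, which are paired by the images of a free basis of $F'$. Hence $\rho^+_M$ is an isomorphism onto a Schottky group, and $\psi^+$ induces a homeomorphism of conformal boundaries. It preserves the Schottky curves, so it extends over the handlebodies. This proves (1).

For any fixed $h_0\in F_d$, both coordinates of $\phi^+(h)^{-1}\phi^+(hh_0)$ tend to $h_0$, uniformly in $h$, as $O$ shrinks. Choose representatives for the orbits of vertices in the universal cover of $H_d$. If the representative $p$ was placed at $x_p$ in Lemma \ref{lemma-large}, place $hp$ at the image of $x_p$ under the relevant coordinate of $\phi^+(h)$. Each tetrahedron of $U^+$ then has nearly the volume of the one it covers, which gives (2). For $U^-$, the reflection and the change of orientation cancel.

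Since the projective structures converge, for large $d$ there are elements $g_p\in\G$, for the representative vertices $p$ of $\widetilde\Tr$, with $|g_p^{-1}-z_p|<\eta/2$ on $D_p$. Set $\mathbf g^+_{hp}=\phi^+(h)(g_p,g_p)$. The inequality in (3) holds when $O$ is small. Both coordinates of $(\mathbf g_p^+)^{-1}\mathbf g_q^+$ are close to the M\"obius map $z_pz_q^{-1}$, which gives the last assertion.
\end{proof}

\section{The Mirror Lemma}

\subsection{Preliminary lemmas}
We use the Klein--Maskit combination theorems in the following form. See \cite[VII.C.2 and VII.E.5]{maskit}, and \cite[\S8]{morgan} for their interpretation in terms of 3-manifolds.

\begin{lemma}[Combination Lemma]\label{lemma-maskit}
Let $X$ be a Kleinian manifold over $M$. Let $A_1,A_2\subset\partial X$ be disjoint closed discs, or disjoint closed annuli that are $\pi_1$-injective in $X$. Let $G_i<\Gamma$ uniformize the component containing $A_i$, and let $\widetilde A_i$ be a component of the preimage of $A_i$ in $\Omega(G_i)$. Suppose that $\widetilde A_1$ and $\widetilde A_2$ have the same stabilizer, and that their closures are the two closed discs bounded by a Jordan curve. In the case of annuli, suppose also that no non-zero powers of the two cores are freely homotopic in $X$.

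Then gluing $A_1$ to $A_2$ gives a Kleinian manifold over $M$. Its holonomy is the natural homomorphism from the amalgam or HNN extension to $\Gamma$, and the rest of $\partial X$ keeps its projective structure.
\end{lemma}

If $A_1$ and $A_2$ lie in the same component, then $G_1$ and $G_2$ may be different conjugates of one group. No parabolics can arise, since $\Gamma$ has none.

\begin{lemma}[Connection Lemma]\label{lemma-connection}
Let $O$ be a neighbourhood of the identity in $\G$. For all sufficiently small $r>0$ and all $g,g'\in\G$, there are $u,u'\in O$ with $(gu)j_r(g'u')^{-1}\in\Gamma$.
\end{lemma}

\begin{proof}
We have $j_r=a_{2\log r}j_1$. The frame flow on $\Gamma\backslash\G$ is mixing, so $\Gamma gOa_{2\log r}$ meets $\Gamma g'Oj_1$ for small $r$. By compactness, the bound on $r$ is uniform in $g$ and $g'$.
\end{proof}

\subsection{Joining the handlebody to its mirror image}
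Let $\Tr'$ be the lift of $\Tr$ to $\partial U^+$. Let $V$ be the double of $U^+$ along small discs about the vertices of $\Tr'$, so that $V$ is the union of $U^+$ and $U^-$. The double of an edge $e$ of $\Tr'$ is a simple closed curve $\beta_e\subset\partial V$. These curves cut $\partial V$ into pairs of pants, one for each triangle.

\begin{lemma}[Mirror Lemma]\label{lemma-mirror}
Given $\delta,\ell_0>0$, there are $\eta,r>0$ with the following property. If $U^\pm$ are as in Proposition \ref{prop-transfer} for this $\eta$, then $V$ is a Kleinian manifold over $M$, with holonomy conjugate to $\rho_M^\pm$ on $U^\pm$. Moreover:
\begin{enumerate}
\item The gluing at a vertex $p$ of $\widetilde\Tr$ is given by an element
\[
\tau_p=(g^+_pu_p)\,j_r\,(g_p^-u_p')^{-1}\in\Gamma,
\]
where $u_p$ and $u'_p$ are within $\eta$ of the identity.
\item For an edge $e$ of $\widetilde\Tr$ from $p$ to $q$, the holonomy $\gamma_e=\tau_q\tau_p^{-1}$ of $\beta_e$ equals $\xi_ea_\ell\xi_e^{-1}$, where $\re\ell>\ell_0$ and $|\im\ell|<\delta$. The element $(g_p^+)^{-1}\xi_e$ lies in a compact set independent of $d$ and $n$.
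\item The quotients $\Se(\xi_e,\theta/2)/\langle\gamma_e\rangle$ are disjoint embedded annuli in $\partial V$, one for each edge of $\Tr'$. Up to isotopy, they are regular neighbourhoods of the curves $\beta_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\eta$ small and then $r$ small. By $o(1)$ we mean a quantity that tends to zero with $\eta$ and $r$, uniformly in everything else. Choose the $\tau_p$ equivariantly by the Connection Lemma. To simplify the notation, absorb $u_p$ and $u'_p$ into $g_p^\pm$. The charts $(g_p^\pm)^{-1}$ are still within $o(1)$ of $z_p$ and $\bar z_p$, and their transition maps are within $o(1)$ of those of the model.

The discs $g_p^\pm(\{|z|\le r\})$ project to disjoint embedded discs in $\partial U^\pm$. The map $\tau_p$ takes the exterior of the disc on the $-$ side onto the interior of the disc on the $+$ side. Gluing these discs gives a Kleinian manifold by the Combination Lemma. On the circle $|z|=r$ we have $j_r(z)=\bar z$, so this manifold is $V$.

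For an edge $e$ from $p$ to $q$, choose $x^\pm\in\G$ with $x^\pm(0)=g_p^\pm(0)$ and $x^\pm(\infty)=g_q^\pm(0)$, such that the maps $b^\pm=(g_p^\pm)^{-1}x^\pm$ are within $o(1)$ of $m_e$ and $\bar m_e$ respectively. Make these choices equivariantly. The lenses $x^\pm(\Se_\theta)$ project to disjoint lenses in $\partial U^\pm$, whose centre lines form a triangulation isotopic to $\Tr'$. Away from the tips this holds because the model lenses are a definite distance apart. At a common tip, the M\"obius maps defining the lenses send the tip exactly to the origin of the chart and are close to those of the model, so the lenses still make definite angles.

Both $b^+$ and $b^-$ fix $0$, and their derivatives there are $\alpha+o(1)$ and $\bar\alpha+o(1)$, where $\alpha=m_e'(0)$. Put $s=\log(r/|\alpha|)$. The maps $a_{-\log r}b^\pm a_s$ are then within $o(1)$ of the rotations by $\pm\arg\alpha$. Since $j_1$ conjugates a rotation to its inverse, we obtain the first of the formulas
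\[
(x^+)^{-1}\tau_px^-=a_s\,u\,j_1\,a_{-s},\qquad (x^+)^{-1}\tau_qx^-=a_t\,u'j_1\,a_{-t}.
\]
The second is the same computation at the other end of $e$. Here $t=-\log r+O(1)$ is real, and $u,u'$ are within $o(1)$ of the identity. Set $\lambda=t-s$, $y_0=x^+a_s$ and $y_1=y_0a_\lambda u'$. Then
\begin{equation}\label{eq-word}
y_0^{-1}\gamma_ey_0=a_\lambda u'a_\lambda u^{-1},\qquad y_1^{-1}\gamma_ey_1=a_\lambda u^{-1}a_\lambda u'.
\end{equation}

The two lenses belonging to $e$, truncated at the gluing circles, meet along an arc on each circle and form a closed chain in $\partial V$. The chains of different edges are disjoint, because the arcs they occupy on a gluing circle are separated by definite gaps. A lift of our chain consists of the $\langle\gamma_e\rangle$-translates of two quadrilaterals. These are the parts of $y_0(\Se_\theta)$ and of $\tau_qx^-(\Se_\theta)=y_1(\Se_\theta)$ that lie between two circles, on which $|y_i^{-1}(z)|$ equals $1+o(1)$ and $e^\lambda(1+o(1))$ respectively.

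Each map in \eqref{eq-word} has a repelling fixed point $z_-$ with $z_-=o(1)$, and an attracting fixed point $z_+$ with $e^\lambda/z_+=o(1)$. To see this, apply its inverse to the unit disc and the map itself to the exterior. The coordinate $(z-z_-)/(1-z/z_+)$ diagonalizes the map, and it equals $z(1+o(1))$ for $1/2\le|z|\le2e^\lambda$. So there are $\xi_0,\xi_1\in\G$ diagonalizing $\gamma_e$, with $\xi_i^{-1}y_i(z)=z(1+o(1))$ in this range. Comparing these coordinates near the circles where the quadrilaterals meet gives
\[
\xi_1=\xi_0a_{\lambda+o(1)},\qquad \gamma_e\xi_0=\xi_1a_{\lambda+o(1)}.
\]
Thus (2) holds with $\xi_e=\xi_0$ and $\ell=2\lambda+o(1)$. The same estimates show that $\Se(\xi_e,\theta/2)$ lies in the interior of the lifted chain, whose stabilizer is $\langle\gamma_e\rangle$. This gives (3).
\end{proof}

\section{The Connector Lemma}

\subsection{Good surfaces}
We recall the reduced complex Fenchel--Nielsen coordinates of \cite{KM1}. A pair of pants has a complex half-length $\hl(C)$ at each cuff $C$. Its \emph{feet} on $C$ are the unit normal vectors that point along its seams. When two pants are glued along $C$, their feet differ by the complex translation $s(C)+i\pi$. A panted surface with a representation in $\G$ is \emph{$(R,\epsilon)$-good} if
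\[
|\hl(C)-R|<\epsilon\qquad\text{and}\qquad |s(C)-1|<\epsilon/R
\]
for all cuffs and all interior cuffs respectively. It is \emph{perfect} if $\hl(C)=R$ and $s(C)=1$. We need two known results.

\begin{theorem}[{\cite[Theorem 2.1]{KM1}}]\label{thm-qc}
Let $K>1$. If $\epsilon$ is small and $R$ is large, then the representation of a closed $(R,\epsilon)$-good surface is conjugate to the perfect Fuchsian representation by a $K$-quasiconformal homeomorphism of $\Sph$.
\end{theorem}

In \cite{KM1} the conjugacy is given on the limit circle, and has a quasiconformal extension with dilatation tending to $1$. The Douady--Earle extension \cite{DE}, applied on the two sides, makes it equivariant on $\Sph$.

\begin{theorem}[\cite{KM1,LM}]\label{thm-dense}
If $\epsilon$ is small and $R$ is large given $M$ and $\epsilon$, there is a closed, possibly disconnected, $(R,\epsilon)$-good surface in $M$ with the following property. Let $\gamma\in\Gamma$ have complex length within $\epsilon/2$ of $2R$, and let $\nu$ be a unit normal vector to its axis. Then some lift of one of the pants has oriented cuff $\gamma$ and a foot within $\epsilon/R$ of $\nu$.
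\end{theorem}

This surface is obtained from the ubiquitous, nearly evenly footed rational measure of \cite[Theorem 2.10]{LM}, by the gluing in \cite[\S3]{KM1}.

We also need an observation about perfect surfaces. An essential arc from a cuff of a perfect pair of pants back to the same cuff has length at least $R$, since the shortest such arc and half of the cuff form a loop homotopic to another cuff. So a geodesic arc of length less than $R$ follows a path without backtracking in the dual graph of the pants decomposition. The number of edges in this path is bounded in terms of $R$. We say that a graph has \emph{large girth} if its girth exceeds this bound by at least $10$.

\subsection{Constructing the connectors}

\begin{lemma}[Connector Lemma]\label{lemma-connector}
For every small $\vartheta>0$ there are $\delta,\ell_0>0$ with the following property. Let $\gamma=\xi a_\ell\xi^{-1}\in\Gamma$, where $\re\ell>\ell_0$ and $|\im\ell|<\delta$. Then there is a Kleinian manifold over $M$ of the form $T\times[0,1]$, where $T$ is a compact connected oriented surface with two boundary components and $\chi(T)<0$, such that
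\begin{enumerate}
\item the two oriented boundary components of $T$ represent $\gamma$ and $\gamma^{-1}$;
\item each of the two annuli of $\partial T\times[0,1]$ has, for a suitable conjugate of the group, a lift with stabilizer $\langle\gamma\rangle$ whose closure is a Jordan disc, and the complementary closed disc lies in $\Se(\xi,\vartheta)\cup\{\xi(0),\xi(\infty)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $K$ close to $1$ given $\vartheta$, then $\epsilon$ small, and then $\ell_0$ large. Set $\delta=\epsilon/20$ and $R=\re\ell/2$. After a change of coordinates, $\xi$ is the identity.

\emph{The surface.} Let $\nu_0$ be the unit normal vector to the axis of $\gamma$ that points to $1$. Choose normal vectors $\nu_1,\dots,\nu_m$, each within $\epsilon/(10R)$ of the one before, such that gluing with shear $1$ to a foot at $\nu_m$ gives a foot at $\nu_0$. By Theorem \ref{thm-dense}, for each $i$ there is a connected closed $(R,\epsilon/10)$-good surface $S_i$ in $M$ with a cuff $C_i$ representing $\gamma$, at which the pants with oriented cuff $\gamma$ has a foot within $\epsilon/(10R)$ of $\nu_i$.

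We pass to a cover of $S_i$ induced by a finite cover of its dual graph. Pants lift homeomorphically to such a cover. By M.~Hall's theorem for free groups, we can arrange that the graph has large girth and that the chosen lift of $C_i$ does not separate. Cut $S_i$ along $C_i$, and glue the $\gamma^{-1}$ end of $S_i$ to the $\gamma$ end of $S_{i+1}$. The new shears are within $4\epsilon/(10R)$ of $1$. We obtain a connected $(R,\epsilon)$-good surface $T$ in $M$ satisfying (1), which has a foot within $\epsilon/R$ of $\nu_0$ at each end.

Next we close up $T$ with an auxiliary surface that need not lie in $M$. Take a closed panted surface whose dual graph has large girth. Give it perfect coordinates, except for one non-separating cuff of half-length $h=\ell/2$. Cut along this cuff to get a surface $T'$, and glue $T'$ to both ends of $T$ with shear $1$. By Theorem \ref{thm-qc}, a $K$-quasiconformal map $\kappa$ conjugates the perfect representation of $T\cup T'$ to the one we have built.

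\emph{The annuli.} Consider the universal cover of the perfect copy of $T$. By the large girth, its boundary lines are at least $R$ apart. Normalize a boundary line to be the geodesic from $0$ to $\infty$, with the surface lying over the positive reals, and assign to it the closure of $\Sph\setminus\Se_{\vartheta/2}$. For large $R$ these discs are pairwise disjoint. Indeed, seen from the midpoint of the common perpendicular of two boundary lines, their two discs shrink to opposite points as $R\to\infty$. The discs, with their two limit points removed, project to the annuli $\partial T\times[0,1]$ in the Kleinian manifold $T\times[0,1]$ of the perfect group. Applying $\kappa$, we get a Kleinian manifold over $M$.

\emph{The position of the annuli.} Fix either end of $T$. Normalize $\kappa$ to fix $0$ and $\infty$ and to conjugate $a_{2R}$ to $a_\ell$, with $T$ on the positive side. It remains to show that $\kappa(\Se_{\vartheta/2})\subset\Se(\xi,\vartheta)$. A small dilatation is not enough for this, because $\kappa$ could turn slowly over the long period $2R$. We use $T'$ to rule this out.

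Let $\Pi$ be the pants of $T'$ at this end. Rescale temporarily so that one of its feet points to $1$. By the hexagon formula, the complex length $\sigma$ of the corresponding seam satisfies $\cosh\sigma=\coth R\,\coth(h/2)$. Therefore
\[
c=\tanh(\sigma/2)=e^{-h/2}\big(1+O(e^{-R})\big).
\]
Beyond the far end of the seam lies a component of the Fuchsian surface obtained from $T'$ by removing its two end pants. Since the shear is real, the limit set of this component lies on the circular arc
\[
w(x)=\frac{x+c}{1+cx},\qquad 0\le x\le\infty,
\]
which is the image of the positive ray under translation by $\sigma$ along the seam. The boundary lines of this component are again at least $R$ apart, so its limit set meets $w([x,1.1x])$ for every $x>0$. On the arc we have $|\arg w|\le|\arg c|\le\epsilon$, and $|w|$ runs from $|c|$ to $1/|c|$.

The feet of $\Pi$ differ by powers of $a_h$, and $|c|^{-2}=|e^h|(1+O(e^{-R}))$. So the arcs belonging to successive feet cover all moduli, apart from arbitrarily small gaps. In our original coordinate, one foot of $\Pi$ points within $O(\epsilon)$ of $-e$ or $-e^{-1}$. We conclude that whenever $1\le x\le e^{2R}$, there is $y<0$ such that
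\[
x\le|\kappa(y)|\le2x,\qquad |\arg(-\kappa(y))|\le C\epsilon,
\]
where $C$ is universal.

Let $z\in\Se_{\vartheta/2}$ with $1\le|\kappa(z)|\le e^{2R}$, and choose such a $y$ for $x=|\kappa(z)|$. As $K\to1$, the $K$-quasiconformal maps fixing $0,1,\infty$ converge uniformly to the identity. Applying this to a rescaling of $\kappa^{-1}$, we see that the arguments of $z/y$ and $\kappa(z)/\kappa(y)$ differ by less than $\vartheta/8$. Hence $|\arg\kappa(z)|\le3\vartheta/4$, and $\kappa(z)\in\Se(\xi,\vartheta)$. Both $\kappa(\Se_{\vartheta/2})$ and the spiral are invariant under $\gamma$, so the inclusion follows.
\end{proof}

\begin{remark}
Moving a foot by inserting good surfaces with two boundary components is a device from \cite[\S2]{sun}.
\end{remark}

\section{The Endgame}

We now prove Theorem \ref{thm-bulk}. Take $\delta$ and $\ell_0$ from the Connector Lemma with $\vartheta=\theta/12$; we may assume $\delta<1<\ell_0$. Then take $\eta$ and $r$ from the Mirror Lemma. For every large $d$ we obtain $n$, $U^\pm$ and $V$. In this section, the words \emph{fixed} and \emph{bounded} mean independent of $d$ and $n$.

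\subsection{Labels and types}
A \emph{labelling} of a triangulated space is a 1-cocycle on its oriented edges with values in $\Gamma\times\Lambda$. It determines a homotopy class of maps to $M\times N$.

After adding collars, we can write $V=U^+\cup V^\circ\cup U^-$. Here $V^\circ$ is a cover of degree $n$ of a fixed manifold, which consists of two copies of $Y\times[0,1]$ joined along discs about the vertices of $\Tr$. We call a side of $\beta_e$ in $\partial V$ the \emph{left} side if its oriented boundary represents $\gamma_e$. Divide an annular neighbourhood of $\beta_e$ into three parallel annuli $A_e^1$, $B_e$, $A_e^2$, from left to right. Triangulate the fixed manifold so that the images of these annuli are subcomplexes and the two copies of $Y$ carry $\Tr$, and lift this triangulation to $V^\circ$.

By cocompactness, we can choose $\zeta_p^\pm\in\Gamma\times\Lambda$ equivariantly so that $(\zeta_p^\pm)^{-1}\mathbf g_p^\pm$ lies in a fixed compact set. Label an edge of $\partial U^\pm$ from $p$ to $q$ by $(\zeta_p^\pm)^{-1}\zeta_q^\pm$. Label the arc joining the two copies of $p$ by $(\zeta_p^+)^{-1}\tau_p\zeta_p^-$ in the $\Gamma$ coordinate and by the identity in the $\Lambda$ coordinate. By Proposition \ref{prop-transfer}(3) and Lemma \ref{lemma-mirror}(1), these labels lie in a fixed compact set, and hence in a fixed finite set.

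The manifold $V^\circ$ deformation retracts onto the union of the two surfaces and the arcs, by the lift of a fixed cellular map. Pulling back, we label $V^\circ$ with elements of a fixed finite set. We extend the labels over $U^\pm$ using $\rho^\pm$. The $\Gamma$ coordinate of this labelling gives the holonomy of the Kleinian manifold $V$.

Let $e$ be an edge from $p$ to $q$. Translate its spiral by the $\Gamma$ coordinate of $(\zeta_p^+)^{-1}$. Then $\gamma_e$ becomes the $\Gamma$ coordinate of the product of the labels around $\beta_e$, so it lies in a fixed finite set, and $\xi_e$ lies in a fixed compact set. Replacing $\xi_e$ by $\xi_ea_c$ for some $|c|<\theta/100$, we may assume that $\xi_e$ lies in a fixed finite set too. The two spirals
\[
\Se(\xi_ea_{\pm i\theta/6},\theta/12)
\]
are disjoint and lie in the spiral of Lemma \ref{lemma-mirror}(3). We call the left one the first \emph{lane} and the right one the second.

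The \emph{type} of an edge $e$ of $\Tr'$ consists of its image in $\Tr$, the labels on the three annuli and on the closed edge path $\beta_e$, and the element $\xi_e$. The types form a fixed finite set.

For each type and each $i\in\{1,2\}$, fix a connector $T\times[0,1]$ for the $i$-th lane. Let $(\gamma,\mu)\in\Gamma\times\Lambda$ be the holonomy of $\beta_e$ for this type. Since $T$ is connected and has two boundary components, there is a homomorphism $\pi_1(T)\to\Z$ with values $1$ and $-1$ on them. Composing with $k\mapsto\mu^k$, we get a homomorphism to $\Lambda$. Both annuli of the connector now have holonomy $(\gamma,\mu)$. So we can fix a triangulation and a labelling of the connector that agree on each of its annuli with those of $A_e^i$. We choose the $\Gamma$ labels to correspond to the lifts in Lemma \ref{lemma-connector}(2). The only ambiguity is a power of $\gamma$, and this is absorbed by rotating the annulus.

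\subsection{Regluing the pants}
Let $E$ be the set of edges of $\Tr'$. For $e\in E$, let $\Pi_l(e)$ and $\Pi_r(e)$ be the pants of $\partial V$ to the left and right of the three annuli.

\begin{lemma}[Regluing Lemma]\label{lemma-reglue}
The pants of $\partial V$ can be partitioned into clusters of bounded size, and there are type preserving involutions $\sigma_1,\sigma_2$ of $E$, such that $\Pi_l(e)$ and $\Pi_r(\sigma_2\sigma_1e)$ lie in the same cluster for every $e$. The involutions may have fixed points.
\end{lemma}

\begin{proof}
Assign to each pair of pants the formal sum of the types of its three cuffs, with the sign $+$ if it lies to the left and $-$ if it lies to the right. These vectors belong to a fixed finite set, and their total is zero. By Dickson's lemma, a finite set of integer vectors has only finitely many minimal non-empty multisets with sum zero. Removing such multisets one at a time, we partition the pants into clusters of bounded size, each with sum zero.

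For each cluster and each type, there are equally many edges of that type with $\Pi_l(e)$ in the cluster and with $\Pi_r(e)$ in the cluster. Choose a bijection from the first set to the second. Together these bijections form a type preserving permutation of $E$. On each of its cycles this permutation is a rotation, and therefore a product $\sigma_2\sigma_1$ of two reflections.
\end{proof}

Take two copies $V_0$ and $V_1$ of $V$. For each $e\in E$ and each $i\in\{1,2\}$, take a copy of the $i$-th connector for the type of $e$. Glue its first annulus to $A^i_e$ in $V_0$ and its second annulus to $A^i_{\sigma_ie}$ in $V_1$. Call the resulting labelled manifold $W$.

\begin{lemma}\label{lemma-W}
The manifold $W$ is a Kleinian manifold over $M$, with holonomy given by the $\Gamma$ labels. Its boundary is incompressible, and its boundary components belong to a fixed finite list of oriented labelled triangulated surfaces.
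\end{lemma}

\begin{proof}
The complementary discs in Lemma \ref{lemma-connector}(2) project to essential annuli inside the lanes. These annuli are pairwise disjoint, and after an isotopy they are the annuli $A_e^i$. We attach the connectors one at a time, each by two applications of the Combination Lemma. The first application is an amalgamation. In the amalgam, no non-zero power of the free boundary curve of $T$ is conjugate into the other factor, because $T$ is not an annulus. So the second application is also allowed. This proves the first assertion.

Each side $T\times\{0\}$ and $T\times\{1\}$ of a connector has one oriented boundary curve representing $\gamma$ and one representing $\gamma^{-1}$. Since $\partial W$ is oriented, each side joins the surface to the left of one gluing annulus to the surface to the right of the other. Start from $\Pi_l(e)$ in $V_j$. We cross a copy of $T$, then the annulus $B_{\sigma_1e}$ in $V_{1-j}$, then a side of another connector, and we arrive at $\Pi_r(\sigma_2\sigma_1e)$ in $V_j$. By the Regluing Lemma, each component of $\partial W$ contains pants from only one cluster. It therefore has boundedly many triangles, and its labels come from a fixed finite set.

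It remains to prove incompressibility. The boundary circles of the gluing annuli cut $\partial W$ into pants, annuli $B_e$, and sides of connectors. Each of these parts is $\pi_1$-injective in its copy of $V$ or its connector. For the pants, this is seen by collapsing $U^+$ and $U^-$ to points: each pair of pants then maps by a homotopy equivalence to the graph formed by three distinct arcs. Also, no part meets both boundary circles of one gluing annulus.

Suppose that there is a compressing disc, and choose one that meets the gluing annuli in as few components as possible. The usual surgeries remove closed curves, and also arcs that are inessential in an annulus. If an arc remained, an outermost one would cut off an arc of the boundary of the disc that lies in a single part and joins the two boundary circles of a gluing annulus. This is impossible. So the disc misses the annuli, which contradicts the injectivity of the parts.
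\end{proof}

\subsection{The proof of Theorem \ref{thm-bulk}}
Let $\Sigma$ be a component of $\partial W$, and let $S<G$ be its group inside the group of the corresponding component of $W$. Since $G$ is convex cocompact and $\Sigma$ is incompressible, $S$ is quasi-Fuchsian. The component $\Omega_\Sigma$ of $\Omega(G)$ that it stabilizes is also a component of $\Omega(S)$. The boundary of a convex hull facing $\Omega_\Sigma$ is determined by the round discs in $\Omega_\Sigma$. Hence the components of $\partial C(G)$ and $\partial C(S)$ facing $\Omega_\Sigma$ are the same immersed surface in $M$.

The labels and the orientation of $\Sigma$ determine this immersed surface. They also determine its identification with $\Sigma$ up to isotopy, and a map $\Sigma\to N$ up to homotopy. For each surface that occurs in the finite list of Lemma \ref{lemma-W}, we fix representatives of these two classes. This defines a fixed finite set $\mathcal S$ of interfaces.

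Identify each component of $W$ with its $C(G)$, and choose $f:W\to N$ in the homotopy class given by the $\Lambda$ labels. After an isotopy and a homotopy near the boundary, $W$ is a convex piece with boundary components from $\mathcal S$.

Let $U$ be the union of the two copies of $U^+$ and the two copies of $U^-$. The rest of $W$ consists of two copies of $V^\circ$ and $2|E|$ connectors from a fixed list. The numbers of edges and triangles of $\Tr'$ are fixed multiples of $n$, so (1) holds. Statement (2), with $\omega=\omega_d$, follows from Proposition \ref{prop-transfer}(2). Since $\omega_d\to\infty$, the theorem is proved. \qed

\section{Appendix}

Here we reduce arbitrary targets to hyperbolic ones. The argument is independent of the rest of the paper. For a manifold with torus boundary, $\|\cdot\|$ denotes the relative simplicial volume. It is multiplicative under finite covers, and additive under connected sums and gluing along incompressible tori \cite{gromov,soma}. We write $N-L$ for the exterior of a link $L$.

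\begin{lemma}\label{lemma-drill}
Let $X$ be a compact oriented 3-manifold that fibres over the circle with connected fibre $\Sigma$, where $\chi(\Sigma)<0$. Let $X_d$ be the corresponding cyclic cover of degree $d$. There are knots $K_d\subset X_d$ with hyperbolic exteriors such that $\limsup\|X_d-K_d\|/d\le\|X\|$.
\end{lemma}

\begin{proof}
By Myers \cite{myers}, there is a knot in $\Sigma\times[0,1]$ whose exterior $Q$ is irreducible, boundary irreducible, atoroidal and anannular. Let $K_d$ be this knot in one of the $d$ copies of $\Sigma\times[0,1]$. Then $X_d-K_d$ is obtained from $Q$ by gluing two incompressible copies of $\Sigma$, so it is irreducible.

Put an incompressible torus in minimal position with respect to $\Sigma$. If it misses $\Sigma$, it is parallel to the boundary of the knot. Otherwise it is cut into boundary parallel annuli in $Q$. By minimality each is parallel to a neighbourhood of a component of $\partial\Sigma\times[0,1]$, so the torus is boundary parallel. The manifold is not Seifert fibred, since $\Sigma$ would be horizontal and would meet every boundary torus. By Thurston's hyperbolization theorem, it is hyperbolic.

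Let $z$ be any real relative fundamental cycle of $X$, and let $z_0$ be the one given by a triangulation in which $\Sigma$ is a subcomplex. Write $z=z_0+\partial b$ in $C_*(X,\partial X)$. Lift each simplex of the three chains to the infinite cyclic cover, so that $z_0$ lifts to one copy of $\Sigma\times[0,1]$, and denote the translates by $z^j,z_0^j,b^j$. Their supports have bounded size, and $\sum_{j\in\Z}(z_0^j+\partial b^j-z^j)=0$. So for a fixed large $m$, the chain
\[
\sum_{j=0}^{d-1}z_0^j+\partial\sum_{j=m}^{d-m}b^j
\]
gives a relative fundamental cycle of $X_d$ of norm at most $d|z|_1+O(1)$, and the chains $b^j$ in it avoid the zeroth copy of $\Sigma\times[0,1]$. Replace $z_0^0$ by a fixed relative fundamental cycle of $Q$ with the same boundary on $\partial(\Sigma\times[0,1])$. This shows that $\|X_d-K_d\|\le d|z|_1+O(1)$.
\end{proof}

\begin{proposition}\label{prop-target}
For a closed 3-manifold $N$, let $h(N)$ be the infimum of $\|N_1\|/\deg g$ over all maps $g:N_1\to N$ of positive degree from closed hyperbolic manifolds. Then $h(N)=\|N\|$.
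\end{proposition}

\begin{proof}
Clearly $h(N)\ge\|N\|$, and $h(N)\le h(N')/D$ whenever there is a map $N'\to N$ of degree $D>0$. Call a non-empty link \emph{admissible} if its exterior is irreducible, has incompressible boundary, and has a fundamental group that is not virtually abelian. We claim that
\begin{equation}\label{eq-link}
h(N)\le\|N-L\|\qquad\text{for every admissible link }L\subset N.
\end{equation}

Suppose first that $N-L$ is hyperbolic. By Thurston's Dehn filling theorem \cite{thurston}, the orbifold with underlying space $N$ and cone angle $2\pi/k$ along $L$ is hyperbolic for large $k$, and its volume tends to $v_3\|N-L\|$. By Selberg's lemma it has a finite manifold cover, and \eqref{eq-link} follows. In general, $N-L$ has a finite cover $X$ that fibres with fibre of negative Euler characteristic; see \cite{agol,PW} and the account in \cite{AFW}. Each cover $X_d\to N-L$ extends to a branched cover of $N$ of the same degree, in which $X_d-K_d$ is a hyperbolic link exterior. So \eqref{eq-link} follows from Lemma \ref{lemma-drill}.

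Fix $\epsilon>0$. Every prime closed 3-manifold $Z$ has a finite cover $Z'$, of some degree $D_Z$, containing an admissible link $L_Z$ with
\[
\|Z'-L_Z\|\le D_Z(\|Z\|+\epsilon).
\]
By geometrization there are three cases. If $Z$ is Seifert fibred, take three regular fibres; the exterior has simplicial volume zero. If $Z$ contains an incompressible torus, take an essential simple curve on it; drilling it inserts the product of a pair of pants and a circle, and does not change the simplicial volume. If $Z$ is hyperbolic, apply Lemma \ref{lemma-drill} to a fibred cover \cite{agol}.

Write $N=Z_1\#\cdots\#Z_m$ with each $Z_i$ prime. By gluing punctured copies of the covers $Z_i'$ along spheres and taking a component, we obtain a cover $N'\to N$ of some degree $D$. It is a connected sum of $D/D_{Z_i}$ copies of each $Z_i'$ and some copies of $S^1\times S^2$. Take the connected sum $L$ of the chosen links in all of these summands. Its exterior is obtained by gluing their exteriors, and products of pants with circles, along incompressible tori. So $L$ is admissible and $\|N'-L\|\le D(\|N\|+m\epsilon)$. By \eqref{eq-link}, $h(N)\le\|N\|+m\epsilon$.
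\end{proof}

\begin{thebibliography}{99}

\bibitem{agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem{bowen} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).

\bibitem{BBB} M. Bridgeman, J. Brock and K. Bromberg, \emph{Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume}, Duke Math. J. 168 (2019).

\bibitem{DLSW} P. Derbez, Y. Liu, H. Sun and S. Wang, \emph{Positive simplicial volume implies virtually positive Seifert volume for 3-manifolds}, Geom. Topol. 21 (2017).

\bibitem{DE} A. Douady and C. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem{FFM} S. Francaviglia, R. Frigerio and B. Martelli, \emph{Stable complexity and simplicial volume of manifolds}, J. Topol. 5 (2012).

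\bibitem{gaifullin} A. Gaifullin, \emph{Universal realisators for homology classes}, Geom. Topol. 17 (2013).

\bibitem{gromov} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{KM1} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012), 1127--1190.

\bibitem{KM2} J. Kahn and V. Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. (2015); arXiv:1101.1330.

\bibitem{lackenby} M. Lackenby, \emph{The volume of hyperbolic alternating link complements}, Proc. London Math. Soc. 88 (2004).

\bibitem{LM} Y. Liu and V. Markovic, \emph{Homology of curves and surfaces in closed hyperbolic 3-manifolds}, Duke Math. J. 164 (2015); arXiv:1309.7418.

\bibitem{LS} Y. Liu and H. Sun, \emph{Virtual 1-domination of 3-manifolds}, Compos. Math. 154 (2018).

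\bibitem{maskit} B. Maskit, \emph{Kleinian groups}, Springer, 1988.

\bibitem{MT} J. Milnor and W. Thurston, \emph{Characteristic numbers of 3-manifolds}, Enseign. Math. 23 (1977).

\bibitem{morgan} J. Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, in The Smith conjecture, Academic Press, 1984.

\bibitem{myers} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993).

\bibitem{PW} P. Przytycki and D. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018).

\bibitem{scott} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem{soma} T. Soma, \emph{The Gromov invariant of links}, Invent. Math. 64 (1981).

\bibitem{sun} H. Sun, \emph{Virtual domination of 3-manifolds}, Geom. Topol. 19 (2015); arXiv:1401.7049.

\bibitem{sun3} H. Sun, \emph{Virtual domination of 3-manifolds III}, arXiv:2210.00402.

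\bibitem{thurston} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
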